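# A Borel–Remmert theorem for locally homogeneous compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the result

A complex manifold is **locally homogeneous** if it has a holomorphic atlas with values in a homogeneous space $G/H$ of a complex Lie group, whose transition maps are locally given by elements of $G$. The group is arbitrary and need not preserve a metric. All manifolds are connected.

**Problem.** Which compact Kähler manifolds are locally homogeneous?

This is the general form of the higher-dimensional uniformization problem studied by Gunning and by Kobayashi and Ochiai. The source paper [McK] does not consider it: that paper classifies parabolic geometries under a sign condition on $c_1$.

### Previous results

The following are the best results I know. I cite from memory and could not search the literature.

- A *homogeneous* compact Kähler manifold is the product of a torus and a flag manifold (Borel–Remmert [BR]).
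- Kobayashi–Ochiai [KO] treated irreducible Hermitian symmetric models on Kähler–Einstein manifolds. McKay [McK] treated all cominuscule models when $c_1<0$.
- For arbitrary models, $c_1=0$ forces a finite cover to be a torus (Biswas, McKay, Dumitrescu; see [BD]). Rational curves can be factored out by a flag bundle [BM1].
- Jahnke–Radloff [JR1, JR2] classified projective manifolds modelled on projective space or on a quadric. They discovered examples fibred in abelian varieties over Shimura curves.
- For projective manifolds with algebraic models, the work of Jahnke–Radloff and Biswas–McKay [BM2] leads, assuming abundance, to abelian schemes over canonically polarized bases. It does not identify these bases or families for a general model.

### The new result

A *torus family* is a proper holomorphic submersion whose fibres are complex tori. A Kähler form on the total space gives a real polarization of the fibres, and hence a period map to a Siegel space.

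A **Kuga family** is a torus family $M\to B$, with $M$ compact Kähler, such that the universal cover $D$ of $B$ is a bounded symmetric domain and the period map on $D$ is totally geodesic. The base or the fibre may be a point, and no section is required.

**Theorem.** *Let $X$ be a locally homogeneous compact Kähler manifold. After replacing $X$ by a finite étale cover, there are maps*
$$X\longrightarrow M\longrightarrow B$$
*such that $X\to M$ is a holomorphic fibre bundle whose fibre is a flag manifold, and $M\to B$ is a Kuga family. Conversely, the total space of every Kuga family is locally homogeneous.*

Thus, up to finite étale covers, the locally homogeneous compact Kähler manifolds without rational curves are exactly the Kuga families.

**Corollary.** *Let $X$ be a locally homogeneous compact Kähler manifold.*

1. *Its universal cover is biholomorphic to $D\times\mathbb C^k\times Z$, with $D$ a bounded symmetric domain and $Z$ a flag manifold.*
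2. *If $X$ is of general type or Kobayashi hyperbolic, it is a quotient of a bounded symmetric domain.*
3. *If $K_X$ is nef, it is semiample.*

There is no hypothesis on the model, the dimension, projectivity, abundance or the sign of $c_1$.

### Method

The key idea of [McK] is that the model produces holomorphic tensors, which a Kähler–Einstein metric forces to be parallel. Here $X$ usually has no such metric. We construct a torus fibration whose base has one, but the model group need not preserve this fibration.

The main work is to produce a transitive Lie algebra on the base from the Zariski closure of the monodromy. Two maximum principles eliminate its radical. McKay's idea then gives both transitivity and local symmetry.

## 2. Notation and quoted results

A *local system of vector fields* on $M$ is a finite-dimensional, $\pi_1(M)$-invariant space of holomorphic vector fields on the universal cover $\widetilde M$. It is *transitive* if it spans every tangent space. A locally homogeneous manifold has a transitive local system $\mathfrak g$ that is a Lie algebra: pull back the infinitesimal action of $G$ by the developing map.

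**(A) Rational curves** [BM1]. A holomorphic Cartan geometry on a compact Kähler manifold drops, along a holomorphic bundle of flag manifolds, to a compact Kähler manifold without rational curves. The Cartan connection is unchanged, so a locally homogeneous structure drops to a locally homogeneous structure.

**(B) Shafarevich maps** (Campana, Kollár; see [CCE]). Let $M$ be compact Kähler and $\rho$ a complex linear representation of $\pi_1(M)$. There is an almost holomorphic fibration such that $\rho$ has finite image on its general fibre. It contracts every irreducible subvariety through a very general point on whose normalization $\rho$ has finite image.

Call $\rho$ *generically large* if the general fibre is a point. In that case a finite étale cover of $M$ is bimeromorphic to a torus family over a projective manifold of general type [CCE, Théorème 1 and §6].

**(C) Kähler–Einstein geometry.** Let $K_B$ be ample, so that $B$ has a Kähler–Einstein metric (Aubin, Yau). Then $TB$ is semistable of negative slope with respect to $K_B$. A holomorphic section of $TB^{\otimes p}\otimes T^*B^{\otimes q}$ is parallel if $p=q$ and zero if $p>q$ [Kob].

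A flag manifold is *cominuscule* if its isotropy algebra has abelian nilradical. If $B$ has a holomorphic Cartan geometry with cominuscule model, then $\widetilde B$ is a bounded symmetric domain [McK, Theorem 1].

**(D) Harder–Narasimhan reduction** (Atiyah–Bott; [AAB]). Consider the adjoint bundle of a principal bundle with connected semisimple group on a polarized projective manifold. The term of its Harder–Narasimhan filtration comprising the slopes $\ge0$ is a parabolic subalgebra on a dense Zariski open set.

**(E) Harmonic metrics** [Co, Si]. A semisimple local system on a compact Kähler manifold has a harmonic metric $h$. Write its flat connection as $\nabla^h+\theta+\theta^*$, with $\nabla^h$ unitary and the *Higgs field* $\theta$ of type $(1,0)$. We use these facts.

- The metric $h$ minimizes energy for every Kähler metric on the base.
- The operators $\nabla^h$ and $\theta$ are independent of the choice of $h$, and are compatible with morphisms and tensor operations. In particular, they preserve local subsystems.
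- We have $d^{\nabla^h}\theta=0$ and $[\theta_v,\theta_w]=0$. The curvature of $\nabla^h$ has type $(1,1)$ and equals $-[\theta_v,\theta_v^*]$ on $(v,\bar v)$.
- For Zariski dense monodromy in a reductive group, a single reduction to a maximal compact subgroup induces harmonic metrics on all algebraic representations, and $\theta$ takes values in the Lie algebra.
- A polarized complex variation of Hodge structure is semisimple. Its Hodge metric is harmonic, and $\nabla^h$ preserves its Hodge decomposition.

We need three consequences. For the *flat* holomorphic structure, the Chern connection is $\nabla^h-\theta+\theta^*$, so its curvature is
$$R(v,\bar v)=-2[\theta_v,\theta_v^*].\tag{1}$$
On a holomorphic disc with $v=\partial_z$, a nonzero flat section $e$ satisfies
$$\partial_z\partial_{\bar z}\log|e|^2=
2\frac{|\theta_ve|^2+|\theta_v^*e|^2}{|e|^2}
-4\frac{|\langle\theta_ve,e\rangle|^2}{|e|^4}\ \ge 0.\tag{2}$$
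If $\sigma$ is nowhere zero, holomorphic for $(\nabla^h)^{0,1}$, and killed by $\theta$, then
$$\partial_z\partial_{\bar z}\log|\sigma|^2\ \ge\ |\theta_v^*\sigma|^2/|\sigma|^2.\tag{3}$$

**Torus families.** For a torus family $f:M\to B$, let $\Lambda$ be the local system of first integral homology groups of the fibres, and put $W=\Lambda\otimes\mathbb C$. The Lie algebras of the fibres form a bundle $L=(W\otimes\mathcal O_B)/F$.

Over a small ball $U$, the universal cover of $f^{-1}U$ is $L|_U\cong U\times\mathbb C^k$. Each $\lambda\in W$ defines a vertical holomorphic vector field $v_\lambda$, constant on each fibre. For $\lambda\in\Lambda$, its time-one flow is the corresponding deck transformation. The $v_\lambda$ form a local system $\mathfrak a$ of commuting vector fields spanning the vertical tangent bundle.

## 3. Two lemmas on vector fields

**Lemma 1.** *Let $\mathfrak g$ be a transitive local system of Lie algebras of vector fields on $M$, with monodromy $\rho:\pi_1(M)\to\operatorname{Aut}\mathfrak g$.*

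*(a) A vector field commuting with $\mathfrak g$ is either zero or nowhere zero.*

*(b) Every germ of vector field normalizing $\mathfrak g$ extends to $\widetilde M$. These fields form a finite-dimensional Lie algebra $\widehat{\mathfrak g}$.*

*(c) If $\mathfrak n$ is the Lie algebra of the Zariski closure of the image of $\rho$, then $[\mathfrak n,\mathfrak n]\subset\operatorname{ad}(\widehat{\mathfrak g})|_{\mathfrak g}$.*

*Proof.* A commuting field is invariant under the local flows of $\mathfrak g$, which are transitive. This proves (a).

The stalks of the normalizer therefore have dimension at most $\dim M+\dim\operatorname{Der}\mathfrak g$. The local flows identify nearby stalks, so their dimension is constant. By the identity theorem the normalizer is a locally constant sheaf. This proves (b).

Let $\mathfrak h$ be the isotropy algebra at a point, and put $\mathfrak d=\operatorname{ad}(\widehat{\mathfrak g})|_{\mathfrak g}$. The germ of a transitive action is determined by the pair $(\mathfrak g,\mathfrak h)$. So a derivation preserving $\mathfrak h$ is induced by a germ of vector field, and belongs to $\mathfrak d$ by (b).

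All isotropy algebras on $\widetilde M$ are conjugate under $\operatorname{Int}\mathfrak g$. Hence $\rho$ takes values in $\operatorname{Int}\mathfrak g\cdot\operatorname{Aut}(\mathfrak g,\mathfrak h)$. The second factor is algebraic and has finitely many components. A finite-index subgroup of the monodromy thus lies in the connected Lie group with Lie algebra $\mathfrak d$.

Consequently $\mathfrak n$ lies in the algebraic hull of $\mathfrak d$. By Chevalley's theorem, a linear Lie algebra and its algebraic hull have the same derived algebra. This proves (c). ∎

**Lemma 2.** *Let $\mathfrak g$ be a local system of vector fields on the total space of a torus family. Then $[\mathfrak a,\mathfrak g]\subset\mathfrak g$. If $\mathfrak g$ has trivial monodromy along the fibres, then $[\mathfrak a,\mathfrak g]=0$.*

*Proof.* Work on $U\times\mathbb C^k$. Fix $b\in U$, with ideal $\mathfrak m$. Let $I\subset\mathbb C[\Lambda]$ be the annihilator of $\mathfrak g$, an ideal of finite codimension. Let $E$ be the space of all holomorphic vector fields killed by $I$, and let $E_m$ be its image modulo $\mathfrak m^m$.

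An element of $E$ defines a section of $TM$ tensored with the flat bundle with fibre $(\mathbb C[\Lambda]/I)^*$. Since the thickened fibre over $b$ is compact, $E_m$ is finite-dimensional. The abelian Lie algebra $W$ acts on it by $\operatorname{ad}v_\lambda$, and $\lambda\in\Lambda$ acts by $\exp(\operatorname{ad}v_\lambda)$.

Say that a field has order at least $j$ if its horizontal coefficients lie in $\mathfrak m^{j+1}$ and its vertical coefficients lie in $\mathfrak m^j$. For $\lambda\in F_b$, the operator $\operatorname{ad}v_\lambda$ raises order, so it is nilpotent on $E_m$. Every weight $\ell$ of $W$ on $E_m$ is therefore a complex linear form on $L_b=W/F_b$.

Distinct weights give distinct characters $e^\ell$ of $\Lambda$, because a complex linear form that is purely imaginary on a full lattice is zero. Thus every $\Lambda$-invariant subspace of $E_m$ is the sum of its intersections with the generalized weight spaces.

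On the generalized weight space of $\ell$, and for $\lambda\in\Lambda$, the operator $\operatorname{ad}v_\lambda-\ell(\lambda)$ is the logarithm of the unipotent operator $e^{-\ell(\lambda)}\exp(\operatorname{ad}v_\lambda)$. It is therefore a polynomial in the deck transformation. So the image of $\mathfrak g$ in $E_m$ is $W$-invariant. If $\Lambda$ acts trivially on this image, so does $W$.

For large $m$, the finite-dimensional space $\mathfrak g+[\mathfrak a,\mathfrak g]$ injects into $E_m$. Both assertions follow. ∎

## 4. The torus fibration

By (A), it suffices to study a locally homogeneous compact Kähler manifold $M$ **without rational curves**. We assume this through §7.

Add to $\mathfrak g$ its centralizer, using Lemma 1. From now on $\mathfrak g$ contains its own centralizer, a property that persists if we enlarge $\mathfrak g$.

**Proposition 3.** *After a finite étale cover, $M$ is a torus family over a projective manifold $B$ with $K_B$ ample, or over a point.*

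*Proof.* **Step 1: a generically large representation.** After a finite cover, the monodromy $\rho$ of $\mathfrak g$ is neat [Ra, Theorem 6.11]. In particular, its image is torsion-free, and no element has a nontrivial root of unity as an eigenvalue.

Let $M^\circ$ be a dense Zariski open set on which the Shafarevich map of $\rho$ is a proper submersion, and let $A$ be a fibre. The monodromy on $A$ is trivial, so $\mathfrak g$ gives sections generating $TM|_A$. Their normal components are constant, because the normal bundle is trivial. Those with zero normal component therefore generate $TA$. By [BR] and the absence of rational curves, $A$ is a torus.

By Lemma 2, the translation fields $v_\lambda$ of this family commute with $\mathfrak g$. So they belong to $\mathfrak g$, and each is zero or nowhere zero. The latter property says that the period map is locally constant. The monodromy on $H_1(A,\mathbb Z)$ then preserves a positive definite form, and so is finite. By neatness it fixes all the $v_\lambda$.

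Since $\pi_1(M^\circ)\to\pi_1(M)$ is onto, the $v_\lambda$ extend to global vector fields on $M$. By Lemma 1(a), the nonzero ones have no zeros. On a compact Kähler manifold, a holomorphic vector field killed by all holomorphic 1-forms has a zero [LS, Theorem 1]. Hence $A\to\operatorname{Alb}M$ is finite onto its image.

It follows that the sum of $\rho$ and a faithful linear representation of $H_1(M,\mathbb Z)/\text{torsion}$ is generically large.

**Step 2: removing the modification.** By (B), after another cover there are a torus family $f':M'\to B'$, with $B'$ of general type, and a bimeromorphic map $\pi:M'\dashrightarrow M$. The map $\pi$ is holomorphic because $M$ has no rational curves.

A modification of manifolds preserves fundamental groups. By Hartogs' theorem, the translation fields of $f'$ therefore descend to a local system $\mathfrak a$ of commuting fields on $M$.

Let $A$ be any fibre of $f'$, of dimension $k$, and let $\omega$ be a Kähler form on $M$. The rank of $\pi|_A$ at $y$ equals the rank of $\mathfrak a$ at $\pi(y)$. It is constant on $A$, by invariance under the flows. The number $\int_A\pi^*\omega^k$ is independent of $A$ and positive for general $A$. Thus $\pi|_A$ is always an immersion.

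So $\mathfrak a$ defines a regular foliation whose leaves $\pi(A)$ are compact and of bounded volume. Such a foliation has finite holonomy groups and a Hausdorff leaf space [Ep]. Let $f:M\to B$ be the map to the leaf space. Near $b$, the space $B$ is a quotient $U=\Delta/G_b$ of a ball by the linearized holonomy group. There is an induced bimeromorphic morphism $g:B'\to B$.

Resolving quotient singularities does not change the fundamental group [Kol, Theorem 7.8], so $g^{-1}U$ is simply connected. Therefore
$$\pi_1(f^{-1}U)\cong\pi_1(f'^{-1}g^{-1}U)$$
is generated by the fundamental group of a general leaf. The holonomy surjection $\pi_1(f^{-1}U)\to G_b$ kills that subgroup. Hence $G_b=1$.

Thus $B$ is smooth and $f$ is a submersion. The coverings $A\to\pi(A)$ have degree one, because fibre volumes are constant in both families and agree generically. So $f$ is a torus family.

**Step 3: ampleness.** The manifold $B$ has the Kähler form $f_*\omega^{k+1}$ and is of general type, so it is projective.

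Suppose that $\mathbb P^1\to B$ is nonconstant. The pulled-back family is Kähler and has constant period map, so it is a principal torus bundle. Since $H^1(\mathbb P^1,\mathcal O)=0$, it is determined by its Chern class in $H^2(\mathbb P^1,\Lambda)$. This class vanishes, because the real Leray spectral sequence of a Kähler family degenerates (Blanchard, Deligne). The family is then a product, which gives a rational curve in $M$.

So $B$ has no rational curves. A projective manifold of general type without rational curves has ample canonical bundle (Mori, Kawamata). ∎

## 5. Two maximum principles

If $B$ is a point, then $M$ is a torus and we are done. Assume $d=\dim B>0$.

By Lemma 2, we may replace $\mathfrak g$ by $\mathfrak g+\mathfrak a$. After a finite cover, the Zariski closure $N\subset\operatorname{Aut}\mathfrak g$ of the monodromy is connected. Stein factorization shows that this cover is still a torus family as in Proposition 3, with the same $\mathfrak a$.

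Let $S$ be the quotient of $N$ by its largest solvable normal subgroup. It is an adjoint semisimple group, with Lie algebra $\mathfrak s$. The fundamental group of a fibre maps trivially to $S$, because the Zariski closure of its image is abelian and normal. Thus $\mathfrak s$ is a semisimple local system on $B$.

**From now on, $\theta$ denotes its Higgs field**, regarded as an $\mathfrak s$-valued form.

**Lemma 4.** *Every nonempty compact set $C\subset B$ has a point $b$ with the following property: if $v\ne0$ is tangent at $b$ to an immersed holomorphic disc contained in $C$, then $[\theta_v,\theta_v^*]\ne0$.*

*In particular, $v\mapsto\theta_v$ is injective on a dense open subset of $B$.*

*Proof.* Let $V$ be the flat bundle on $M$ with fibre $\mathfrak g$. The surjection $V\to TM\to f^*TB$ gives a nowhere vanishing holomorphic section $s$ of $\bigwedge^dV^*\otimes f^*K_B^{-1}$.

Filter $\bigwedge^dV^*$ by flat subbundles with irreducible quotients. Take the smallest step that contains $s$ at every point of $f^{-1}C$, and let $E$ be its irreducible quotient in the filtration. Projection gives a continuous section $\bar s$ of $E\otimes f^*K_B^{-1}$ over $f^{-1}C$. It is not identically zero, and it is holomorphic on every disc in $f^{-1}C$.

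The bundle $E$ comes from a representation $\tau$ of the reductive quotient of $N$, whose Lie algebra is the sum of $\mathfrak s$ and a centre. The centre contributes nothing to commutators. By (E) and (1), the Chern curvature of the harmonic metric on $E$, in any direction lying over $v$, is $-2\tau([\theta_v,\theta_v^*])$.

Give $K_B$ a metric of positive curvature. Let $x$ maximize $|\bar s|$ on $f^{-1}C$, and put $b=f(x)$. A disc as in the statement lifts locally through $x$. If $[\theta_v,\theta_v^*]=0$, then $E\otimes f^*K_B^{-1}$ has negative definite curvature at $x$ along the lift. So $\log|\bar s|^2$ has positive Laplacian at a maximum, which is impossible.

Taking $C=B$ shows that $\theta$ is injective at one point. Since $\theta$ is holomorphic, it is generically injective. ∎

**Proposition 5.** *There is no nonzero local system of commuting vector fields on $B$. Consequently, every local system of Lie algebras of vector fields on $B$ is a semisimple Lie algebra.*

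*Proof.* Suppose that $\mathfrak i\ne0$ is a commuting system. Passing to a subsystem, assume it is irreducible, and give it a harmonic metric. Let $\alpha:\mathfrak i\otimes\mathcal O_B\to TB$ be evaluation, with maximal rank $r\ge1$. The continuous function
$$w=\Big\|\bigwedge\nolimits^r(\theta\circ\alpha)\Big\|$$
is not identically zero, by Lemma 4. Let $C$ be the compact set on which it attains its maximum.

Fix any $b\in C$. Choose $\xi_1,\dots,\xi_r\in\mathfrak i$ independent at $b$, and let $\Sigma$ be a small piece of their orbit through $b$. Since the fields commute, the subspace $\mathfrak i_b$ of fields vanishing at $b$ vanishes on all of $\Sigma$. Hence, along $\Sigma$,
$$\bigwedge\nolimits^r(\theta\circ\alpha)=e\otimes\sigma,\qquad
\sigma=\theta_{\xi_1}\wedge\dots\wedge\theta_{\xi_r},$$
where $e\in\bigwedge^r(\mathfrak i/\mathfrak i_b)^*\subset\bigwedge^r\mathfrak i^*$ is **flat**.

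The section $\sigma$ is holomorphic for $(\nabla^h)^{0,1}$. It is killed by the Higgs field, because the values of $\theta$ commute. By (2) and (3), both summands in
$$\log w=\log|e|+\log|\sigma|$$
are plurisubharmonic on $\Sigma$. The maximum principle shows that $\Sigma\subset C$ and that both summands are pluriharmonic.

For $v\in T_b\Sigma$, inequality (3) now gives $\operatorname{ad}(\theta_v^*)\sigma=0$. So $\operatorname{ad}(\theta_v^*)$ preserves the abelian subspace $\theta(T_b\Sigma)$. The Hermitian element $c=[\theta_v,\theta_v^*]$ therefore commutes with $\theta_v$. Taking traces in the adjoint representation,
$$\operatorname{tr}(c^2)=\operatorname{tr}([c,\theta_v]\theta_v^*)=0.$$
Thus $c=0$. Since $b\in C$ was arbitrary, this contradicts Lemma 4.

For the last assertion, a nonzero radical contains a nonzero characteristic abelian ideal, which would be a commuting local system. ∎

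## 6. The base is locally symmetric

### 6.1. A Lie algebra on the base

Define
$$\mathfrak e=\{\xi\in\widehat{\mathfrak g}:\operatorname{ad}\xi|_{\mathfrak g}\in[\mathfrak n,\mathfrak n]\}.$$
This is a monodromy-invariant Lie algebra. By Lemma 1 it surjects onto $[\mathfrak n,\mathfrak n]$. The kernel is the centralizer of $\mathfrak g$, which is abelian because it lies in $\mathfrak g$. Hence $\mathfrak e/\operatorname{rad}\mathfrak e\cong\mathfrak s$ as local systems.

The subspace $\mathfrak a\subset\mathfrak g$ is monodromy-invariant, hence $N$-invariant. So $\mathfrak e$ normalizes $\mathfrak a$ and preserves the vertical distribution. The fibres of $\widetilde M\to\widetilde B$ are connected, so $\mathfrak e$ projects to a local system $\mathfrak q$ of Lie algebras of vector fields on $B$. Let $\mathfrak e_0$ be the kernel of this projection.

By Proposition 5, $\mathfrak q$ is semisimple. Therefore $\operatorname{rad}\mathfrak e\subset\mathfrak e_0$, and
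$$\mathfrak s=\mathfrak s_0\oplus\mathfrak q,\qquad \mathfrak s_0=\mathfrak e_0/\operatorname{rad}\mathfrak e.$$

We next describe the Hodge structure on $\mathfrak a$. The kernel of $\lambda\mapsto v_\lambda$ is $W_0=\bigcap_{b\in\widetilde B}F_b$. The flat Hermitian form given by the polarization is definite on $W_0$. So $\mathfrak a\cong W_0^\perp$ is a polarized complex variation of Hodge structure on $B$, with two summands
$$\mathfrak a=\mathfrak a'_b\oplus\mathfrak a''_b.$$
Here $\mathfrak a'_b$ consists of the fields vanishing on the fibre over $b$. Grade $\operatorname{End}\mathfrak a$ in degrees $-1,0,1$, with $\operatorname{End}^{-1}=\operatorname{Hom}(\mathfrak a',\mathfrak a'')$. The Higgs field $\vartheta$ of $\mathfrak a$ has degree $-1$.

**Lemma 6.** *The $\mathfrak s_0$-component of $\theta$ vanishes.*

*Proof.* Let $\mathfrak k$ be the image of $\mathfrak e_0$ in $\operatorname{End}\mathfrak a$. The kernel of $\mathfrak e_0\to\mathfrak k$ consists of vertical fields that are constant on fibres, so it is abelian. Thus $\mathfrak s_0$ is a quotient local system of $\mathfrak k$. It suffices to prove $[\vartheta,\mathfrak k]=0$.

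Since $\mathfrak a$ is a semisimple local system, $N$ acts on it through a reductive group. Hence $[\mathfrak n,\mathfrak n]$ has semisimple image in $\operatorname{End}\mathfrak a$. The algebra $\mathfrak k$ is an ideal of this image, so the trace form is nondegenerate on $\mathfrak k$.

Bracketing with a vertical field preserves vanishing along a fibre. So every $\xi\in\mathfrak k$ preserves $\mathfrak a'$, and has the form $\xi_0+\xi_1$. By (E), $[\vartheta_v,\xi]$ lies in $\mathfrak k$. Its component $[\vartheta_v,\xi_0]$ of degree $-1$ therefore vanishes. For $\xi,\eta\in\mathfrak k$ we obtain
$$\operatorname{tr}([\vartheta_v,\xi]\eta)
=\operatorname{tr}([\vartheta_v,\xi_1]\eta_0)
=-\operatorname{tr}(\xi_1[\vartheta_v,\eta_0])=0.$$
Nondegeneracy gives $[\vartheta_v,\xi]=0$. ∎

### 6.2. Its isotropy algebras

**Lemma 7.** *The isotropy algebras $\mathfrak q_b$, for $b\in\widetilde B$, lie in a single conjugacy class $Y$ of parabolic subalgebras of $\mathfrak q$.*

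*Proof.* By (C), $TB$ is semistable of negative slope. Evaluation $\mathfrak q\otimes\mathcal O_B\to TB$ therefore kills the Harder–Narasimhan term of slopes $\ge0$. By (D), $\mathfrak q_b$ is parabolic of constant dimension outside a proper analytic subset of $\widetilde B$. The complement of that subset is connected, so these parabolics belong to one conjugacy class $Y$.

Let $b$ be arbitrary. Since $Y$ is compact, there are general points $b_j\to b$ with $\mathfrak q_{b_j}\to\mathfrak p\in Y$. Then $\mathfrak p\subset\mathfrak q_b$. Moving the $b_j$ by flows of elements of $\mathfrak q$ tending to zero, we may assume $\mathfrak q_{b_j}=\mathfrak p$.

Suppose that $\mathfrak q_b\ne\mathfrak p$. These two parabolics contain a common Borel subalgebra. So some simple root gives an $\mathfrak{sl}_2$-triple $(e_+,h,e_-)$ in $\mathfrak q_b$ with $e_+,h\in\mathfrak p$ and $e_-\notin\mathfrak p$.

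A semisimple algebra of holomorphic vector fields is linearizable at a common zero [GS]. In linearizing coordinates at $b$, the point $b_j$ is a vector in a finite-dimensional $\mathfrak{sl}_2$-module killed by $e_+$ and $h$. It is then killed by $e_-$, contradicting $\mathfrak q_{b_j}=\mathfrak p$. ∎

### 6.3. Applying McKay's idea

**Proposition 8.** *The algebra $\mathfrak q$ is transitive, $Y$ is cominuscule, and $\widetilde B$ is a bounded symmetric domain.*

*Proof.* The map $\gamma:\widetilde B\to Y$, $b\mapsto\mathfrak q_b$, is holomorphic and equivariant under both $\mathfrak q$ and $\pi_1(B)$. It restricts to a local biholomorphism on each $\mathfrak q$-orbit. This gives a holomorphic splitting
$$TB=\mathcal F\oplus\mathcal G,$$
where $\mathcal F$ is spanned by $\mathfrak q$ and $\mathcal G=\ker d\gamma$.

By (C), the projections are parallel for the Kähler–Einstein metric. So that metric is locally a Kähler product, with form $\omega_{\mathcal F}+\omega_{\mathcal G}$. In product coordinates, $\gamma$ depends only on the $\mathcal F$-variables. The fields in $\mathfrak q$ are tangent to $\mathcal F$ and $\gamma$-related to fields on $Y$, so they too are independent of the $\mathcal G$-variables.

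Let $\nabla^{LC}$ be the Levi-Civita connection. For large $m$, the formula
$$h_0(\xi,\xi)_b=\sum_{j=0}^m\big|(\nabla^{LC})^j\xi(b)\big|^2$$
defines a Hermitian metric on the local system $\mathfrak q$. It is constant along $\mathcal G$.

Split the energy of a metric into its $\mathcal F$-part and its $\mathcal G$-part. The harmonic metric $h$ on $\mathfrak q$ minimizes energy for every Kähler form $t\omega_{\mathcal F}+\omega_{\mathcal G}$ with $t>0$. After cancelling the common volume factor, this says
$$t^{-1}E_{\mathcal F}(h)+E_{\mathcal G}(h)\le t^{-1}E_{\mathcal F}(h_0).$$
Letting $t\to\infty$ gives $E_{\mathcal G}(h)=0$. So the $\mathfrak q$-component of $\theta$ vanishes on $\mathcal G$. Lemma 6 gives $\theta|_{\mathcal G}=0$, and Lemma 4 gives $\mathcal G=0$.

Thus $\mathfrak q$ is transitive, and $\gamma$ is the developing map of a structure on $B$ modelled on $Y$.

The Killing form identifies $T_b^*B$ with the nilradical of $\mathfrak q_b$. The bracket of these nilradicals is a holomorphic section of $TB\otimes TB\otimes T^*B$, so it vanishes by (C). Hence $Y$ is cominuscule, and McKay's theorem in (C) shows that $\widetilde B$ is a bounded symmetric domain. ∎

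*Remark.* The bracket argument applies to curved parabolic geometries as well. It confirms the expectation in [McK] that no noncominuscule parabolic geometry exists when $c_1<0$.

## 7. The period map

Write $D=\widetilde B$. Let $\mathcal D$ be the bounded symmetric domain of maximal definite subspaces of $\mathfrak a$ having the same sign as $\mathfrak a'$. Define
$$\Phi:D\to\mathcal D,\qquad b\mapsto\mathfrak a'_b.$$
We have $F_b=W_0\oplus\mathfrak a'_b$. Both $\mathcal D$ and the Siegel space are totally geodesic in the corresponding domain of subspaces of $W$. It therefore suffices to show that $\Phi$ is totally geodesic.

The bundle $\Phi^*T\mathcal D$ is $\operatorname{End}^{-1}$, and the pulled-back Levi-Civita connection is $\nabla^h$. The map $\Phi$ is $\mathfrak e$-equivariant, and $\mathfrak e$ acts transitively on $D$. Hence the image of $d\Phi$ is the projection to $\operatorname{End}^{-1}$ of the local subsystem $\operatorname{ad}(\mathfrak e)|_{\mathfrak a}\subset\operatorname{End}\mathfrak a$.

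By (E), this subsystem and this projection are both $\nabla^h$-parallel. So $d\Phi$ has constant rank and parallel image, and the local images of $\Phi$ are totally geodesic. By analytic continuation, $\Phi$ is a submersion into a complete totally geodesic complex submanifold $D'\subset\mathcal D$. This $D'$ is a bounded symmetric domain.

The simple ideals of $\mathfrak q$ split $TB$ into holomorphic subbundles. Because $Y$ is cominuscule, their fibres are irreducible and pairwise inequivalent isotropy modules. The kernel of $d\Phi$ is $\mathfrak q$-invariant, so it is a sum of some of these subbundles. By (C) and de Rham's theorem, $D=D_1\times D_2$, and $\Phi$ factors through a local biholomorphism $\Phi_1:D_1\to D'$.

The pullback by $\Phi$ of the metric of $\mathcal D$ is $\pi_1(B)$-invariant and positive definite on $TD_1$. Since $B$ is compact, it is uniformly comparable there to the Kähler–Einstein metric. So the pullback metric on $D_1$ is complete. Thus $\Phi_1$ is a covering, and hence a biholomorphism.

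Biholomorphisms preserve Bergman metrics, and all symmetric Kähler metrics on a bounded symmetric domain have the same Levi-Civita connection. Therefore $\Phi$ is totally geodesic, and $M\to B$ is a Kuga family.

Pulling back the flag bundle of (A) along the finite covers used above proves the first assertion of the Theorem. ∎

## 8. The converse and the Corollary

**Proof of the converse.** Let $M\to B$ be a Kuga family. It is a torsor under $L/\Lambda$, with a class $\eta\in H^1(B,\mathcal O(L)/\Lambda)$. Put $W_{\mathbb R}=\Lambda\otimes\mathbb R$. We first show that the torsor has locally constant transition functions. This argument is familiar from the work of Campana–Claudon–Eyssidieux and Claudon on Kähler torus families.

By Deligne's Hodge theory with coefficients [Zu, §2], $H^1(B,W)$ is a real Hodge structure of types $(-1,1),(0,0),(1,-1)$. Its map to $H^1(B,\mathcal O(L))$ is the projection onto the $(-1,1)$-part. Hence $H^1(B,W_{\mathbb R})\to H^1(B,\mathcal O(L))$ is onto. It follows that
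$$H^1(B,\mathcal O(L)/W_{\mathbb R})\longrightarrow H^2(B,W_{\mathbb R})$$
is injective.

The image of $\eta$ in the right-hand group is the real Chern class of the torsor, which vanishes by degeneration of the Leray spectral sequence. So $\eta$ comes from $H^1(B,W_{\mathbb R}/\Lambda)$. In other words, $M$ is glued from pieces of $L/\Lambda$ by translations by flat sections of $W_{\mathbb R}$.

The totally geodesic period map is equivariant for a homomorphism $\mathfrak{aut}(D)\to\mathfrak{sp}(W_{\mathbb R})$, and it extends equivariantly to the compact dual $\check D$ [Sa]. Write $x\mapsto F_x$ for the extension. The algebraic group
$$G_1=\{(g,u)\in\operatorname{Aut}(\check D)\times GL(W):uF_x=F_{gx}\text{ for all }x\}$$
is transitive on $\check D$ and contains the monodromy of the family. So $G_1\ltimes W$ acts transitively on the total space of $W/F$ over $\check D$. The gluing just described gives $M$ an atlas in this homogeneous space. ∎

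**Proof of the Corollary.**

1. Since $D$ is Stein and contractible, the torus family pulled back to $D$ has a section, and $L$ is trivial there. Hence $\widetilde M\cong D\times\mathbb C^k$. The flag bundle over this contractible Stein manifold is trivial by Grauert's Oka principle.
2. Either hypothesis forces both the flag fibre and the torus fibre to be points.
3. If $K_X$ is nef, the flag fibre is a point. We have $K_M=f^*(K_B\otimes\det L^*)$, where $K_B$ is ample and the Hodge bundle $\det L^*$ is semipositive (Griffiths). So $K_M$ is semiample, and semiampleness descends along finite étale covers. ∎
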